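\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage{enumitem}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title[Spiral point defects of Oseen--Frank minimizers]
{Spiral Point Defects of Oseen--Frank Minimizers\\ and the Failure of Monotonicity}
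\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimizer of the Oseen--Frank energy need not have a homogeneous tangent map. For a non-empty open set of positive splay, twist, and bend constants, we construct a director field $n:\R^3\setminus\{0\}\to\Sph^2$ that is a logarithmic spiral and is the unique minimizer, for its own boundary values, in every bounded Lipschitz domain. Its blow-up limits at the origin fill a circle, and none of them is homogeneous. Hence no monotonicity formula of any form can force homogeneity in this model. We also show that the normalized energy itself fails to be monotone whenever splay exceeds twist and bend is large. This answers the monotonicity question of Lin and Liu in the negative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Variational setting}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. The Oseen--Frank energy of a director field $n\in H^1(\Omega;\Sph^2)$ is given by
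\[
2E_{\mathrm{OF}}(n;\Omega)=\int_\Omega\Bigl\{k_1(\dv n)^2+k_2(n\cdot\curl n)^2+k_3|n\times\curl n|^2-(k_2+k_4)S(n)\Bigr\}\dd x,
\]
where
\begin{equation}\label{eq:S}
S(n):=(\dv n)^2-\operatorname{tr}((\nabla n)^2)=\dv\bigl((\dv n)n-(n\cdot\nabla)n\bigr).
\end{equation}
The splay, twist, and bend constants $k_1,k_2,k_3$ are positive, and $k_4\in\R$. We call $n$ a \emph{minimizer} in $\Omega$ if it has least energy among $\Sph^2$-valued maps with the same trace. By \eqref{eq:S}, this notion does not involve $k_4$.

Minimizers are preserved by dilations and by the action $n\mapsto Rn(R^{-1}\cdot)$ of $R\in O(3)$. A \emph{blow-up limit} of $n$ at $a$ is a limit in $H^1_{\mathrm{loc}}(\R^3)$ of maps $n(a+\rho_j\,\cdot)$ with $\rho_j\downarrow0$. A map is \emph{homogeneous} if it is invariant under all dilations. The basic example is the radial hedgehog
\[
h(x):=\frac{x}{|x|},
\]
which solves the Euler--Lagrange system for all values of the constants. We denote by $R_\theta$ the rotation through the angle $\theta$ about $e_3$.

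\subsection{Previous results and the tangent map problem}

If $k_1=k_2=k_3$, minimizers are minimizing harmonic maps, and the normalized energy
\[
\Theta_n(a,r):=r^{-1}E_{\mathrm{OF}}(n;B_r(a))
\]
is non-decreasing in $r$ when $k_4=0$. Schoen and Uhlenbeck~\cite{SU} deduced from this that blow-up limits are homogeneous and that singularities are isolated. The limit is unique by Simon~\cite{Simon}, and it has the form $Rh$ with $R\in O(3)$ by Brezis, Coron, and Lieb~\cite{BCL}. White's examples of non-uniqueness~\cite{White} use other targets, and their blow-up limits are still homogeneous.

For unequal constants, Hardt, Kinderlehrer, and Lin~\cite{HKL86,HKL88} proved that minimizers are compact and that the singular set has dimension less than one. Almgren and Lieb~\cite{AL} showed that singularities remain isolated for nearly equal constants. The lack of a monotonicity formula is the recognized obstacle to a general theory; see, for example,~\cite{CL}. Lin and Liu~\cite[p.~302]{LinLiu} asked three questions: is the normalized energy monotone, are singularities isolated, and are minimizers smooth near the boundary? Dai, Fu, Wang, and Wang~\cite{DFWW} recently answered the third question affirmatively, using a boundary stress measure in place of monotonicity. One may hope that some substitute also recovers the homogeneous picture of a point defect in the interior. Our main result shows that this picture is false.

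\begin{theorem}[Spiral point defects]\label{thm:main}
There is $c_0>0$ with the following property. Suppose that
\[
15<\frac{k_1}{k_2}<15+c_0,\qquad \frac{k_3}{k_2}\geq K,
\]
where $K<+\infty$ depends, locally uniformly, on $k_1/k_2$. Then there exist $\varpi\neq0$ and
\[
n\in C^\infty(\R^3\setminus\{0\};\Sph^2)\cap H^1_{\mathrm{loc}}(\R^3;\Sph^2)
\]
such that the following statements hold.
\begin{enumerate}[label=$(\arabic*)$]
\item In every bounded Lipschitz domain, $n$ is the unique minimizer with its own boundary values.
\item For all $t\in\R$ and $x\neq0$,
\begin{equation}\label{eq:spiral}
n(e^tx)=R_{\varpi t}\,n(R_{-\varpi t}x).
\end{equation}
\item $R_\theta n(R_{-\theta}\,\cdot)=n$ if and only if $\theta\in\frac{2\pi}{5}\mathbb Z$.
\end{enumerate}
In particular, the blow-up limits of $n$ at the origin form the circle $\{R_\theta n(R_{-\theta}\,\cdot):\theta\in\R\}$, and none of them is homogeneous.
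\end{theorem}

The energy is the classical one, and competitors may have arbitrary singularities. The theorem excludes every modification of the monotonicity formula that could serve its usual purpose.

\begin{corollary}[No monotonicity formula detects homogeneity]\label{cor:main}
Let the constants and $n$ be as in Theorem~\ref{thm:main}. Let $\mathcal M(v,r)$ be a real quantity, defined for entire minimizers $v$ and $r>0$, that is monotone in $r$ and satisfies $\mathcal M(v(\rho\,\cdot),r)=\mathcal M(v,\rho r)$ for all $\rho>0$. Then $\mathcal M(n,\cdot)$ is constant, although $n$ is not homogeneous.
\end{corollary}

\begin{proof}
For $\rho=\exp(2\pi/(5|\varpi|))$ we have $n(\rho\,\cdot)=n$. Thus $t\mapsto\mathcal M(n,e^t)$ is both monotone and periodic.
\end{proof}

The first question of Lin and Liu, taken literally, has a negative answer in a much larger range.

\begin{theorem}[Failure of monotonicity]\label{thm:mono}
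Let $k_1>k_2>0$ and $k_4\in\R$. For all sufficiently large $k_3$, there are a minimizer $v$ in $B_1$ with smooth boundary data and a point $a\in B_{1/4}$ such that $\Theta_v(a,\cdot)$ is strictly decreasing on $[\frac14,\frac12]$.
\end{theorem}

The singularity in Theorem~\ref{thm:main} is isolated, so the second question of Lin and Liu is not decided here. The constants $c_0$ and $K$ are not explicit.

The spirals are small perturbations of $h$, whose own minimality has a long history. It is the unique minimizer if $k_1\leq k_2$~\cite{Lin,Ou}. It is unstable if $k_3<8(k_1-k_2)$~\cite{Helein}, and linearly stable otherwise~\cite{CT,KO}. Bousquet and Lamy~\cite{BL} recently proved minimality for $k_1\leq k_2+c\min\{k_2,k_3\}$ with a small $c>0$. Their tool is a stability estimate modulo translations for the Dirichlet energy. Proposition~\ref{prop:min} below has the same form as their estimate, but it concerns a different regime and has a different proof.

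\subsection{Strategy of the proof}

The proof of Theorem~\ref{thm:main} has two independent parts.

First, we show that for large $k_3$ every odd solution that is close to $h$ at all scales is a global minimizer. The only dangerous term in the energy expansion is a Hardy term. We absorb it into the bend energy after choosing the best center, by a compactness argument. This requires a Liouville theorem for $H^1$ fields without bend, which we derive from a third-order transport identity. The transport viewpoint is inspired by the kinetic formulation of Jabin, Otto, and Perthame~\cite{JOP}.

Second, we construct the solution. Normalize $k_1=1$, put $\delta=(k_3-k_2)^{-1}$, and write $n\approx h+\delta U$, where $U$ is a tangent field on $\Sph^2$ depending on the slow variable $\tau=\delta\log|x|$. As $\delta\to0$, the Euler--Lagrange system becomes
\[
U_\tau+(\dv U)U+(\curl U)JU=-\nabla\dv U-2U-k_2J\nabla\curl U,
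\]
where $J$ is the rotation by a right angle in the tangent plane. Homogeneous maps are steady states of this equation, and spirals are rotating waves. At $k_2=\frac1{15}$, harmonics of degree five become neutral, and we follow a bifurcating branch with cyclic symmetry. We refer to~\cite{IG,CLM} for bifurcation with $O(3)$ symmetry, and to Field~\cite{Field} and Krupa~\cite{Krupa} for the principle that patterns with little symmetry can drift along their group orbits.

The reduced equation is a gradient up to third order, so the drift is invisible at that order. The decisive step is to compute its coefficient at fourth order and to prove that it does not vanish.

\section{Minimality near the radial hedgehog}

\subsection{Normalization and terminology}

From now on,
\[
k_1=1,\qquad k_2=\gamma\in(0,1],\qquad \kappa:=k_3-k_2>0,\qquad b(n):=(n\cdot\nabla)n.
\]
For unit fields $b(n)=-n\times\curl n$. Hence $E_{\mathrm{OF}}=E-\frac12(k_2+k_4)\int S$, where
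\[
E(n;\Omega):=\int_\Omega W(n)\dd x,\qquad 2W(n):=(\dv n)^2+\gamma|\curl n|^2+\kappa|b(n)|^2.
\]
The Euler--Lagrange system is $\cE(n)=\lambda n$, with $\lambda=\cE(n)\cdot n$ and
\begin{equation}\label{eq:EL}
\cE(n):=-\nabla\dv n+\gamma\curl\curl n+\kappa\bigl[(\nabla n)^Tb-(n\cdot\nabla)b-(\dv n)b\bigr],\qquad b=b(n).
\end{equation}
The derivative of $W$ with respect to the gradient is the matrix
\begin{equation}\label{eq:WP}
W_{\nabla n}(n)\xi=(\dv n)\xi+\gamma\curl n\times\xi+\kappa(n\cdot\xi)b(n).
\end{equation}

We write $r=|x|$, $u_a=u(\cdot-a)$, and $\|\cdot\|$ for the norm of $L^2(\R^3)$. Let $\dot H^1$ be the space of $w\in L^6(\R^3;\R^3)$ with $\nabla w\in L^2$. On this space,
\[
\|w/r\|\leq2\|\nabla w\|,\qquad \|w\|_{L^6}\leq C\|\nabla w\|,\qquad \|\nabla w\|^2=\|\dv w\|^2+\|\curl w\|^2.
\]
For $\eta\geq0$, let $\cU_\eta$ be the set of $u\in C^2(\R^3\setminus\{0\};\Sph^2)$ such that
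\[
u(-x)=-u(x),\qquad r^j|\nabla^j(u-h)|\leq\eta\quad\text{for }j=0,1,2.
\]
This class is invariant under dilations. We fix a smooth radial cut-off $\zeta$ with $\zeta=1$ on $B_1$ and support in $B_2$, and put $\zeta_R=\zeta(\cdot/R)$.

\subsection{Rigidity of fields without bend}

For partially regular maps with radial boundary data, the next statement goes back to Ou~\cite{Ou}. We need it with no regularity beyond $H^1$.

\begin{lemma}\label{lem:rigid}
Let $v\in H^1_{\mathrm{loc}}(\R^3;\Sph^2)$ satisfy $b(v)=0$ and $v-h\in L^6(\R^3)$. Then $v=h_a$ for some $a\in\R^3$.
\end{lemma}

\begin{proof}
Put $s=\dv v$ and $S=S(v)$. Identity \eqref{eq:S} holds in distributions, so $\dv(sv)=S$. As in~\cite{BCL}, let
\[
D:=(v\cdot\partial_2v\times\partial_3v,\ v\cdot\partial_3v\times\partial_1v,\ v\cdot\partial_1v\times\partial_2v).
\]
At a point where $v=e_3$, the third row and the third column of $\nabla v$ vanish. If $d$ is the determinant of the remaining block, then $S=2d$ and $D=de_3$. By rotation invariance, $Sv=2D$ almost everywhere.

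\medskip\noindent
\emph{Step 1: a transport identity.}
For $\Phi\in C_c^\infty(\R^3\times\Sph^2)$, set $\cT\Phi(x,\xi)=\xi\cdot\nabla_x\Phi(x,\xi)$ and $\Phi^v(x)=\Phi(x,v(x))$. Since $b(v)=0$, we have $v\cdot\nabla\Phi^v=(\cT\Phi)^v$. Two integrations by parts give
\[
\int(\cT^3\Phi)^v=-\int s\,(\cT^2\Phi)^v=\int S\,(\cT\Phi)^v=2\int D\cdot(\nabla_x\Phi)^v.
\]
Suppose that $\Phi(x,\cdot)$ has mean zero for every $x$. Then $\Phi\,\mathrm{vol}_{\Sph^2}=\mathrm d_\xi\vartheta$ for a smooth family of one-forms $\vartheta(x)$ on $\Sph^2$, which we extend to $\R^3\times\R^3$ with compact support. The exact form $\mathrm d(\mathrm d_x\vartheta)$ restricts to $-\mathrm d_x\Phi\wedge\mathrm{vol}_{\Sph^2}$. Its pull-back under $x\mapsto(x,v(x))$ is therefore $-D\cdot(\nabla_x\Phi)^v\dd x$. The pull-back is quadratic in $\nabla v$, so Stokes' theorem extends from smooth $\R^3$-valued maps to $v$. We obtain
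\begin{equation}\label{eq:transport}
\int(\cT^3\Phi)^v\dd x=0\qquad\text{whenever }\int_{\Sph^2}\Phi(\cdot,\xi)\dd\xi\equiv0.
\end{equation}

\medskip\noindent
\emph{Step 2: identities inherited from hedgehogs.}
Let $f\in C_c^\infty(\R^3\times\Sph^2)$ satisfy $\int f(x,h_a(x))\dd x=0$ for all $a\in\R^3$. We claim that $\int f^v=0$. Define
\[
\Phi(x,\xi):=\frac12\int_0^\infty\ell^2f(x+\ell\xi,\xi)\dd\ell.
\]
Then $\cT^3\Phi=-f$. Polar coordinates about $a$ show that $\Phi(a,\cdot)$ has mean zero. For large $|x|$ and $k\leq2$, we have $|\cT^k\Phi|\leq C|x|^{2-k}$, and $\cT^k\Phi(x,\xi)=0$ unless $x\cdot\xi<0$. Applying \eqref{eq:transport} to $\zeta_R\Phi$, we find
\[
\Bigl|\int f^v\dd x\Bigr|\leq\frac CR\,\bigl|\{v\cdot h<0\}\bigr|.
\]
The set on the right has finite measure because $v-h\in L^6$. The claim follows as $R\to+\infty$.

\medskip\noindent
\emph{Step 3: conclusion.}
For $\phi\in C_c^\infty(\R^3)$, take
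\[
f(x,\xi)=\xi_i\,\partial_j\phi-\tfrac12(\xi\cdot\nabla\phi)(\delta_{ij}-\xi_i\xi_j).
\]
For any unit field without bend, the vanishing of all these integrals is the weak form of
\begin{equation}\label{eq:umbilic}
\nabla v=\sigma(I-v\otimes v),\qquad\sigma=\tfrac12\dv v.
\end{equation}
Every $h_a$ satisfies \eqref{eq:umbilic}, and hence so does $v$. It follows that $S=2\sigma^2$ and $\dv(\sigma v)=\sigma^2$. Since $\nabla v$ is symmetric, $\Delta v=2\nabla\sigma$. On the other hand, the divergence of \eqref{eq:umbilic} gives $\Delta v=\nabla\sigma-\sigma^2v$. Thus
\[
\nabla\sigma=-\sigma^2v\in L^1_{\mathrm{loc}}.
\]
For $\eps>0$, the function $1/\max\{\sigma,\eps\}$ has gradient $v\mathbf 1_{\{\sigma>\eps\}}$ and so is $1$-Lipschitz. If $\sigma>0$ on a set of positive measure, these functions are locally bounded, uniformly in $\eps$. Then $\sigma>0$ almost everywhere and $\nabla(1/\sigma)=v$. By \eqref{eq:umbilic}, $x-v/\sigma$ is a constant $a$, which means that $v=h_a$. Otherwise, the same argument for $-v$ shows that $v=-h_a$ or that $v$ is constant. Both contradict $v-h\in L^6$.
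\end{proof}

\subsection{A Hardy inequality modulo translations}

By scaling, $\|\nabla(h_a-h)\|^2$ is a positive multiple of $|a|$. For $u\in\cU_\eta$, we have $u_a-u\in\dot H^1$. Splitting $\R^3$ at $r=2|a|$ gives
\begin{equation}\label{eq:translate}
\|\nabla(u_a-u)-\nabla(h_a-h)\|^2\leq C\eta^2|a|.
\end{equation}
Hence $\|\nabla(u_a-u)\|^2$ is comparable to $|a|$ when $\eta$ is small. If $v-u\in\dot H^1$, the function $a\mapsto\|\nabla(v-u_a)\|$ is therefore continuous and attains its minimum. We call a minimum point a \emph{best center} of $v$.

\begin{lemma}\label{lem:hardy}
For every $\theta>0$ there are $\eta_\theta,C_\theta>0$ with the following property. Let $u\in\cU_{\eta_\theta}$, let $v:\R^3\to\Sph^2$ satisfy $v-u\in\dot H^1$, and let $a$ be a best center of $v$. Then $w=v-u_a$ satisfies
\begin{equation}\label{eq:hardy}
\Bigl\|\frac{w}{|x-a|}\Bigr\|^2\leq\theta\|\nabla w\|^2+C_\theta\|b(v)-b(u_a)\|^2.
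\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:hardy} fails with $C_\theta=j$ for some $u_j\in\cU_{1/j}$ and $v_j$. After translating $v_j$, the best center is $0$. The three terms in \eqref{eq:hardy} scale in the same way, so after a dilation $w_j=v_j-u_j$ satisfies
\[
\|\nabla w_j\|=1,\qquad\|w_j/r\|^2>\theta,\qquad\|b(v_j)-b(u_j)\|^2\leq4/j.
\]
Along a subsequence, $w_j\to w$ weakly in $\dot H^1$ and almost everywhere. The unit field $v=h+w$ has $b(v)=0$, because $b(u_j)\to0$ in $L^2_{\mathrm{loc}}$. By Lemma~\ref{lem:rigid}, $w=h_a-h$ for some $a$. The choice of center and \eqref{eq:translate} give
\[
1\leq\bigl\|\nabla w_j-\nabla\bigl((u_j)_a-u_j\bigr)\bigr\|^2\to1-\|\nabla(h_a-h)\|^2.
\]
Thus $a=0$ and $w=0$. Since $|w_j|\leq2$, and since H\"older's inequality gives
\[
\int_{\{r>R\}}\frac{|w_j|^4}{r^2}\leq\frac CR\|w_j\|_{L^6}^4,
\]
dominated convergence yields $\||w_j|^2/r\|\to0$.

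Now multiply the identity
\[
b(v_j)-b(u_j)=(u_j\cdot\nabla)w_j+(w_j\cdot\nabla)u_j+(w_j\cdot\nabla)w_j
\]
by $w_j/r$ and integrate. The left side tends to zero. So does the last term, which is at most $\|\nabla w_j\|\,\||w_j|^2/r\|$. In the other two terms, replacing $u_j$ by $h$ causes an error $O(1/j)$. We are left with
\[
o(1)=\int\frac{\partial_rw_j\cdot w_j}{r}+\int\frac{|w_j|^2-(w_j\cdot h)^2}{r^2}
=\frac12\|w_j/r\|^2-\|(w_j\cdot h)/r\|^2.
\]
The constraint gives $w_j\cdot u_j=-\frac12|w_j|^2$, so the last norm tends to zero. This contradicts $\|w_j/r\|^2>\theta$.
\end{proof}

\subsection{Energy comparison}

\begin{proposition}[Nearly radial solutions are minimizers]\label{prop:min}
For every $\gamma_*\in(0,1)$ there are $\kappa_0\geq1$ and $\eta_0>0$ with the following property. Let $\gamma\in[\gamma_*,1]$, $\kappa\geq\kappa_0$, and $\kappa\eta\leq\eta_0$. Let $u\in\cU_\eta$ solve the Euler--Lagrange system in $\R^3\setminus\{0\}$. If $v\in H^1_{\mathrm{loc}}(\R^3;\Sph^2)$ equals $u$ outside $B_\rho$, then
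\begin{equation}\label{eq:stability}
E(v;B_\rho)-E(u;B_\rho)\geq\frac\gamma4\min_{a\in\R^3}\|\nabla(v-u_a)\|^2.
\end{equation}
The left side vanishes only if $v=u$.
\end{proposition}

\begin{proof}
Let $a$ be a best center and $w=v-u_a$. Let $\lambda$ be the multiplier of $u$. Since $b(h)=0$ and $\cE(h)=2h/r^2$, we have
\begin{equation}\label{eq:multiplier}
r|b(u)|\leq C\eta,\qquad|r^2\lambda-2|\leq C\kappa\eta.
\end{equation}

\medskip\noindent
\emph{Exact expansion.}
The difference $W(v)-W(u_a)$ is the sum of the linearization of $W$ at $u_a$, applied to $w$, and the remainder $\mathcal R$ given by
\[
2\mathcal R=(\dv w)^2+\gamma|\curl w|^2+\kappa|b(v)-b(u_a)|^2+2\kappa\,b(u_a)\cdot(w\cdot\nabla)w.
\]
We test the equation for $u_a$ with $\zeta_Rw$. This is allowed across the point $a$, because $w$ is bounded and $|W_{\nabla n}(u_a)|\leq C/|x-a|$. Using $u_a\cdot w=-\frac12|w|^2$, we obtain
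\begin{equation}\label{eq:expansion}
\int\zeta_R\bigl(W(v)-W(u_a)\bigr)=\int\zeta_R\Bigl(\mathcal R-\frac{\lambda_a}2|w|^2\Bigr)-\int w\cdot W_{\nabla n}(u_a)\nabla\zeta_R.
\end{equation}

\medskip\noindent
\emph{The translation costs no energy.}
Since $u$ is odd, $\nabla u$, $W(u)$, and $W_{\nabla n}(u)$ are even, while $\nabla\zeta_R$ is odd. For large $R$, on the support of $\nabla\zeta_R$,
\[
w=(a\cdot\nabla)u+O(R^{-2}),\qquad W_{\nabla n}(u_a)=W_{\nabla n}(u)+O(R^{-2}).
\]
The leading part of the last integrand in \eqref{eq:expansion} is odd, so that integral is $O(R^{-1})$. For the same reason,
\[
\int\zeta_R\bigl(W(u_a)-W(u)\bigr)=\int\bigl(\zeta_R(x+a)-\zeta_R(x)\bigr)W(u)=O(R^{-1}).
\]
Letting $R\to+\infty$, we conclude that
\[
2E(v;B_\rho)-2E(u;B_\rho)=\int_{\R^3}\bigl(2\mathcal R-\lambda_a|w|^2\bigr).
\]

\medskip\noindent
\emph{Coercivity.}
By \eqref{eq:multiplier} and Hardy's inequality, for small $\eta_0$ the last integral is at least
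\[
(\gamma-C\eta_0)\|\nabla w\|^2+\kappa\|b(v)-b(u_a)\|^2-3\Bigl\|\frac w{|x-a|}\Bigr\|^2.
\]
Apply Lemma~\ref{lem:hardy} with $\theta=\gamma_*/12$. Choosing $\kappa_0\geq3C_\theta$, $\eta_0\leq\eta_\theta$, and $C\eta_0\leq\gamma_*/4$ gives \eqref{eq:stability}.

If the left side of \eqref{eq:stability} vanishes, then $v=u_a$, so $u_a=u$ outside $B_\rho$. If $a\neq0$, then $u(x+ja)=u(x)$ for all $j\in\mathbb N$ and all $x\perp a$ with $|x|>\rho$. This is impossible for $\eta<\frac12$, because $h(x+ja)\to a/|a|$, which is orthogonal to $h(x)$.
\end{proof}

\section{The rotating-wave equation}

\subsection{Logarithmic coordinates and the large-bend limit}

Write $x=e^t\omega$ with $\omega\in\Sph^2$. When applied to functions or tangent fields on $\Sph^2$, the symbols $\nabla,\dv,\Delta$ denote the intrinsic operators. We put $JU=\omega\times U$ and $\curl U=-\dv JU$, so that
\[
\nabla_UU=\tfrac12\nabla|U|^2+(\curl U)JU.
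\]
Let $n=f\omega+V$, where $V(t,\cdot)$ is a tangent field and $f=(1-|V|^2)^{1/2}$. Then
\begin{equation}\label{eq:polar}
\begin{aligned}
r\dv n&=2f+f_t+\dv V,\\
r\curl n&=(\curl V)\omega+J(V+V_t-\nabla f),\\
r\,b(n)&=(ff_t+\nabla_Vf-|V|^2)\omega+f(V+V_t)+\nabla_VV.
\end{aligned}
\end{equation}
Since $n\cdot\omega>0$, the Euler--Lagrange system is equivalent to the vanishing of the component of $r^2(\cE(n)-\lambda n)$ tangent to $\Sph^2$ at $\omega$. This is an elliptic system for $V$ when $V$ is small. By \eqref{eq:EL} and \eqref{eq:polar}, its linearization at $V=0$ is
\begin{equation}\label{eq:jacobi}
k_3(V_{tt}+V_t)=L_\gamma V,\qquad L_\gamma:=-\nabla\dv-2-\gamma J\nabla\curl.
\end{equation}
The operator $L_\gamma$ is elliptic and self-adjoint. For spherical harmonics $Y_j$ of degree $j\geq1$,
\begin{equation}\label{eq:spectrum}
L_\gamma\nabla Y_j=\bigl(j(j+1)-2\bigr)\nabla Y_j,\qquad L_\gamma J\nabla Y_j=\bigl(\gamma j(j+1)-2\bigr)J\nabla Y_j,
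\end{equation}
and these fields span a dense subspace; compare~\cite{CT,KO}. Define
\[
N(U):=(\dv U)U+(\curl U)JU.
\]

\begin{lemma}\label{lem:limit}
Let $\kappa=1/\delta$ and $V(t,\omega)=\delta U(\tau,\omega)$ with $\tau=\delta t$. The tangential component of $\delta^{-1}r^2(\cE(n)-\lambda n)$ is a smooth function of $\gamma$, $\delta$, and the two-jet of $U$ in $(\tau,\omega)$, up to and including $\delta=0$. At $\delta=0$ it equals
\[
L_\gamma U-U_\tau-N(U).
\]
\end{lemma}

\begin{proof}
All remainders below are powers of $\delta$ times smooth functions of the stated variables. By \eqref{eq:polar},
\[
\mathbf b:=rb=\delta U+\delta^2\bigl(U_\tau+\nabla_UU-|U|^2\omega\bigr)+O(\delta^3).
\]
Differentiating once more, we find
\begin{align*}
r^2(\nabla n)^Tb&=\mathbf b-(\mathbf b\cdot\omega)\omega+\tfrac12\delta^2\nabla|U|^2+O(\delta^3),\\
r^2\bigl[(n\cdot\nabla)b+(\dv n)b\bigr]&=\mathbf b+\delta^2\bigl(U_\tau+\nabla_UU-|U|^2\omega+(\dv U)U\bigr)+O(\delta^3).
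\end{align*}
Thus the bend term in $r^2\cE(n)$ has tangential part $-\delta(U_\tau+N(U))+O(\delta^2)$ and radial part $O(\delta)$. The other two terms together have tangential part
\[
-\delta(\nabla\dv U+\gamma J\nabla\curl U)+O(\delta^2)
\]
and radial part $2+O(\delta)$. Hence $r^2\lambda=2+O(\delta)$, and the tangential part of $r^2\lambda n$ is $2\delta U+O(\delta^2)$.
\end{proof}

Let $\varphi$ be the longitude about $e_3$ and let $\cL$ be the Lie derivative along $\partial_\varphi$. We look for rotating waves
\begin{equation}\label{eq:wave}
U(\tau,\omega)=R_{\beta\tau}U(R_{-\beta\tau}\omega),
\end{equation}
for which $\partial_\tau=-\beta\cL$. By invariance under rotations and dilations, it suffices to solve the equation at $\tau=0$.

Let $\mathcal X^k$ be the space of $C^{k,1/2}$ tangent fields that are odd and invariant under $R_{2\pi/5}$. By Lemma~\ref{lem:limit} and $O(3)$ invariance, the equation takes the form $F(U,\beta,\gamma,\delta)=0$. Here $F$ is a smooth map from a neighborhood of $(0,0,\frac1{15},0)$ in $\mathcal X^2\times\R^3$ to $\mathcal X^0$, and
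\begin{equation}\label{eq:F0}
F(U,\beta,\gamma,0)=L_\gamma U+\beta\cL U-N(U).
\end{equation}

\subsection{Bifurcation from harmonics of degree five}

We write $\fint$ for the average over $\Sph^2$, and $\langle\cdot,\cdot\rangle$ for the corresponding inner product. Set $z=\omega_3$, $q=1-z^2$, and
\[
A:=z(8-56q+63q^2),\qquad B:=\sqrt{21}\,q^{5/2},\qquad\psi=\psi_y:=A+yB\cos5\varphi.
\]
The function $A$ is eight times the fifth Legendre polynomial, and $\Delta\psi=-30\psi$. All explicit computations below use only the rules
\begin{equation}\label{eq:rules}
\begin{aligned}
\Delta(q^s\cos m\varphi)&=\bigl[(4s^2-m^2)q^{s-1}-2s(2s+1)q^s\bigr]\cos m\varphi,\\
\Delta(zq^s\cos m\varphi)&=z\bigl[(4s^2-m^2)q^{s-1}-(2s+1)(2s+2)q^s\bigr]\cos m\varphi,\\
\fint q^k&=\frac{(2k)!!}{(2k+1)!!}.
\end{aligned}
\end{equation}
The operator $\Delta+2$ is invertible on even functions. The even solution of $(\Delta+2)P=\psi^2$ is
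\[
P=P_0+yP_1\cos5\varphi+y^2P_2\cos10\varphi,
\]
where
\begin{equation}\label{eq:P}
\begin{aligned}
P_0&=\tfrac14\bigl(64q-224q^2+448q^3-420q^4+147q^5\bigr)\\
&\qquad+\tfrac{y^2}{72}\bigl(256-128q-32q^2-16q^3-10q^4-7q^5\bigr),\\
P_1&=\tfrac16Bz(4q-7q^2),\qquad P_2=-\tfrac7{72}q^5.
\end{aligned}
\end{equation}

Odd tangent fields have the form $\nabla f_1+J\nabla f_2$ with $f_1$ even and $f_2$ odd. By \eqref{eq:spectrum}, the kernel of $L:=L_{1/15}$ in $\mathcal X^2$ is spanned by
\[
J\nabla A,\qquad J\nabla(B\cos5\varphi),\qquad J\nabla(B\sin5\varphi).
\]
Let $\Pi$ be the orthogonal projection onto it. It commutes with $L_\gamma$ and $\cL$, and $L$ is an isomorphism between the complements of the kernel in $\mathcal X^2$ and $\mathcal X^0$. Put $U_1=J\nabla\psi_y$. For $y$ near $1$ and small $(\eps,\beta,\gamma-\frac1{15},\delta)$, the implicit function theorem gives a smooth family $U^\perp$ with $\Pi U^\perp=0$ such that
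\[
U=\eps U_1+U^\perp\quad\text{solves}\quad(I-\Pi)F(U,\beta,\gamma,\delta)=0.
\]
We substitute
\[
30\gamma-2=\eps^2\mu,\qquad\beta=\eps^2\hat\beta,
\]
and define the reduced map $\mathcal F(y,\mu,\hat\beta;\eps,\delta):=\eps^{-3}\,\Pi F$, which has three components.

\begin{proposition}[The bifurcating branch]\label{prop:branch}
At $\delta=0$, the map $\mathcal F$ extends smoothly to $\eps=0$. For small $\eps$, it has a smooth curve of zeros $(y,\mu,\hat\beta)(\eps)$ with
\[
y(0)=1,\qquad\mu(0)<0,\qquad\hat\beta(0)=0.
\]
Along this curve, the derivative of $\mathcal F$ with respect to $(y,\mu,\hat\beta)$ is invertible.
\end{proposition}

\begin{proof}
\emph{Step 1: expansion.}
We have $N(U_1)=15\nabla\psi^2$, which is orthogonal to the kernel. Therefore, at $\delta=0$,
\begin{equation}\label{eq:series}
\begin{aligned}
U&=\eps U_1+\eps^2U_2+\eps^3U_3+O(\eps^4),\\
N(U)&=\eps^2N(U_1)+\eps^3N_3+\eps^4N_4+O(\eps^5),
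\end{aligned}
\end{equation}
where $LU_2=N(U_1)$ and $LU_3=(I-\Pi)N_3$. Explicitly,
\begin{equation}\label{eq:N3}
U_2=\nabla p,\qquad p=-15P,\qquad N_3=J\bigl(\Delta p\,\nabla\psi-30\psi\nabla p\bigr).
\end{equation}
Thus $\mathcal F$ extends smoothly to $\eps=0$, where it equals $\mu U_1+\hat\beta\cL U_1-\Pi N_3$.

\medskip\noindent
\emph{Step 2: the cubic term is a gradient.}
If $\chi$ is a harmonic of degree five, then
\[
\nabla\psi\cdot\nabla\chi=\tfrac12(\Delta+60)(\psi\chi),\qquad\dv(\psi\nabla\chi)=\tfrac12\Delta(\psi\chi).
\]
Hence, for every smooth $f$,
\begin{equation}\label{eq:pairing}
\fint\bigl(\Delta f\,\nabla\psi-30\psi\nabla f\bigr)\cdot\nabla\chi=\frac12\fint\Delta f\,(\Delta+90)(\psi\chi).
\end{equation}
Taking $f=p$ gives
\begin{equation}\label{eq:gradient}
\langle N_3,J\nabla\chi\rangle=-\frac{15}8DG(\psi)[\chi],\qquad G(\psi):=\fint\psi^2\,\Delta(\Delta+90)(\Delta+2)^{-1}\psi^2.
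\end{equation}
The quartic form $G$ is rotation invariant. We test the equation $\mathcal F=0$ at $\eps=0$ with $J\nabla\chi$, for $\chi=\partial_\varphi\psi$, $\psi$, and $\partial_y\psi$. After elimination, it becomes the triangular system
\begin{equation}\label{eq:triangular}
\hat\beta=0,\qquad\mu=-\frac{G(\psi_y)}{4\fint\psi_y^2},\qquad\frac{\mathrm d}{\mathrm dy}\,\frac{G(\psi_y)}{(\fint\psi_y^2)^2}=0.
\end{equation}

\medskip\noindent
\emph{Step 3: non-degeneracy.}
Since $\Delta(\Delta+90)=(\Delta+2)(\Delta+88)-176$ and $\fint\psi^2\Delta\psi^2=-40\fint\psi^4$, we have
\[
G=48\fint\psi^4-176\fint\psi^2P.
\]
From \eqref{eq:rules} and \eqref{eq:P},
\begin{gather*}
\fint\psi^2=\frac{64}{33}(3+2y^2),\qquad\fint\psi^4=\frac{4096}{46189}(1009+1012y^2+504y^4),\\
\fint\psi^2P=\frac{2048}{415701}(2691+5388y^2+896y^4).
\end{gather*}
Consequently,
\[
\frac{G(\psi_y)}{(\fint\psi_y^2)^2}=\frac{3080}{4199}\Bigl[43+324\Bigl(\frac{1-y^2}{3+2y^2}\Bigr)^2\Bigr].
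\]
This function is positive and has a non-degenerate minimum at $y=1$. So \eqref{eq:triangular} has a non-degenerate solution with $y=1$ and $\mu<0$, and the implicit function theorem completes the proof.
\end{proof}

\subsection{The speed of rotation}

\begin{proposition}[Non-zero drift]\label{prop:drift}
On the curve of Proposition~\ref{prop:branch}, $\hat\beta'(0)\neq0$.
\end{proposition}

\begin{proof}
Put $\chi=\partial_\varphi\psi$, and pair the equation \eqref{eq:F0} with $\cL U_1=J\nabla\chi$. The term $L_\gamma U$ contributes nothing, and neither does $N(U_1)$. By \eqref{eq:gradient} and the rotation invariance of $G$, the same is true of $N_3$, for every $y$. Thus \eqref{eq:series} gives
\[
\hat\beta'(0)\,\langle\cL U_1,\cL U_1\rangle=I,\qquad I:=\langle N_4,J\nabla\chi\rangle\big|_{y=1}.
\]
From now on $y=1$, so that $\Pi N_3=\mu(0)U_1$.

\medskip\noindent
\emph{Step 1: elimination of $U_3$.}
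Let
\[
\{f,g\}:=J\nabla f\cdot\nabla g=f_\varphi g_z-f_zg_\varphi,
\]
and recall that $\fint f_1\{f_2,f_3\}$ is totally antisymmetric. Put $H=\{\psi,\chi\}$, and let $\sigma$ be the mean-zero solution of $\Delta\sigma=H$. Define
\[
X:=\fint P\psi H,\qquad Z:=\fint\{\psi,P\}P_\varphi,\qquad M:=\fint\psi\sigma Q,\qquad Q:=(\Delta+30)P=28P+\psi^2.
\]
We claim that
\begin{equation}\label{eq:I}
I=-210\,(16X-44Z+15M).
\end{equation}
Write $U_3=\nabla p_3+J\nabla\psi_3$. Then
\[
N_4=\Delta p\,\nabla p+\Delta p_3\,J\nabla\psi-\Delta\psi_3\,\nabla\psi-30\psi\,JU_3.
\]
Separating the terms containing $\psi_3$ from those containing $p_3$, and using \eqref{eq:pairing} for the latter, we obtain $I=T_1+T_2+T_3$, where
\[
T_1=\fint\Delta p\,\{\chi,p\},\qquad T_2=\fint H(\Delta+30)\psi_3,\qquad T_3=\frac12\fint\Delta p_3\,(\Delta+90)(\psi\chi).
\]

Since $\Delta p=-15(\psi^2-2P)$, the first term is
\[
T_1=225\fint\psi^2\{\chi,P\}=450X.
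\]

For the second term, pair $LU_3=N_3-\mu(0)U_1$ with $J\nabla\sigma$. Since $\fint\psi H=0$, we get
\[
T_2=15\langle N_3,J\nabla\sigma\rangle=-225\fint\bigl[(\psi^2-2P)\nabla\psi-30\psi\nabla P\bigr]\cdot\nabla\sigma.
\]
Here $\fint\psi^2\nabla\psi\cdot\nabla\sigma=-\frac13\fint\psi^3H=0$. The identity
\[
2\fint f_1\nabla f_2\cdot\nabla f_3=\fint\bigl(f_2f_3\Delta f_1-f_1f_3\Delta f_2-f_1f_2\Delta f_3\bigr)
\]
gives $2\fint P\nabla\psi\cdot\nabla\sigma=M-X$ and $2\fint\psi\nabla P\cdot\nabla\sigma=-M-X$. Hence
\[
T_2=-3600X-3150M.
\]

For the third term, take the divergence of the equation for $U_3$:
\[
-(\Delta+2)\Delta p_3=\dv N_3=\{\psi,\Delta p+30p\}=-420\{\psi,P\}.
\]
Since $2\psi\chi=(\Delta+2)P_\varphi$ and $\fint\{\psi,P\}\psi\chi=-X$, it follows that
\[
T_3=105\fint\{\psi,P\}(88P_\varphi+2\psi\chi)=9240Z-210X.
\]
Adding the three terms proves \eqref{eq:I}.

\medskip\noindent
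\emph{Step 2: reduction to polynomials.}
Primes now denote $\mathrm d/\mathrm dz$. We have
\[
A'=120-420q+315q^2,\qquad BB'=-105zq^4,\qquad H=25(BB'+A'B\cos5\varphi).
\]
By \eqref{eq:rules}, $\sigma=25(\sigma_0+\sigma_1\cos5\varphi)$ with
\[
\sigma_0=\tfrac1{30}z(128+64q+48q^2+40q^3+35q^4),\qquad\sigma_1=\tfrac1{10}B(-8+40q-35q^2).
\]
By \eqref{eq:P}, $Q=Q_0+Q_1\cos5\varphi+Q_2\cos10\varphi$, and
\begin{align*}
72P_0&=256+1024q-4064q^2+8048q^3-7570q^4+2639q^5,\\
18Q_0&=2944-10112q+62272q^2-145264q^3+145460q^4-52780q^5,\\
Q_1&=\tfrac13Bz(48-280q+280q^2),\qquad Q_2=\tfrac{70}9q^5.
\end{align*}
Averaging in $\varphi$ gives $X=25\fint F_X$, $Z=25\fint F_Z$, and $M=25\fint F_M$, where
\begin{align*}
F_X&=P_0\bigl(ABB'+\tfrac12A'B^2\bigr)+\tfrac12P_1(AA'B+B^2B')+\tfrac14P_2A'B^2,\\
F_Z&=B\bigl(\tfrac12P_1P_0'-\tfrac14P_1P_2'+\tfrac12P_2P_1'\bigr)-A'\bigl(\tfrac12P_1^2+2P_2^2\bigr)-B'P_1P_2,\\
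F_M&=Q_0\bigl(A\sigma_0+\tfrac12B\sigma_1\bigr)+\tfrac12Q_1(A\sigma_1+B\sigma_0)+\tfrac14Q_2B\sigma_1.
\end{align*}
After substituting $z^2=1-q$, these are polynomials in $q$ of degree at most $12$. Their coefficients are rational, with denominators prime to $23$. We need only the two highest coefficients:
\[
\begin{array}{c|cc}
 & q^{11} & q^{12}\\ \hline
\frac{24}{1225}F_X & -50603 & 47439/4\\[3pt]
\frac{24}{1225}F_Z & 305/9 & 0\\[3pt]
\frac{24}{1225}F_M & -360580/9 & 10542
\end{array}
\]

\medskip\noindent
\emph{Step 3: non-vanishing.}
Write $\frac{24}{1225}(16F_X-44F_Z+15F_M)=\sum_{k\leq12}c_kq^k$. By \eqref{eq:rules}, the denominator of $\fint q^k$ is prime to $23$ for $k\leq10$ and divisible by $23$ for $k=11$. Moreover, $\fint q^{12}=\frac{24}{25}\fint q^{11}$. If $I=0$, then $25c_{11}+24c_{12}\equiv0$ modulo $23$, that is, $c_{11}+12c_{12}\equiv0$. However, the table gives
\[
9(c_{11}+12c_{12})=24862736=23\cdot1080988+12.
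\]
Therefore $I\neq0$.
\end{proof}

\begin{remark}
Although it is not needed, the full evaluation gives
\[
X=-\frac{2^{17}\cdot5^3}{3\cdot11\cdot17\cdot19\cdot23},\qquad Z=\frac2{39}X,\qquad M=2X.
\]
\end{remark}

\begin{remark}[Role of the symmetry]
A reflection in a plane containing $e_3$ reverses the sign of $\beta$, and so does a half-turn about a horizontal axis. A profile with either symmetry cannot rotate. The mixed mode $A+B\cos5\varphi$ is chosen so that the field $U_1$ has neither. Its oddness is what allows translations at no cost in Proposition~\ref{prop:min}.
\end{remark}

\section{Proofs of the main theorems}

\subsection{Existence of spiral minimizers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa_0,\eta_0$ be given by Proposition~\ref{prop:min} with $\gamma_*=\frac1{16}$.

\medskip\noindent
\emph{Step 1: the limiting wave.}
By Propositions~\ref{prop:branch} and~\ref{prop:drift}, there are $\eps_0>0$ and $C_1<+\infty$ such that, for $0<\eps\leq\eps_0$, the branch at $\delta=0$ satisfies
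\begin{equation}\label{eq:open}
y>\tfrac12,\qquad0<|\beta|<1,\qquad\|U\|_{C^2}<C_1\eps,\qquad\gamma>\tfrac1{16}.
\end{equation}
Since $\mu(0)<0$, we may assume that $\gamma(\eps)=\frac1{30}(2+\eps^2\mu(\eps))$ is strictly decreasing on $[0,\eps_0]$. We shall decrease $\eps_0$ once more in Step~3, by an amount depending only on $C_1$ and $\eta_0$. Define $c_0$ by $15+c_0=1/\gamma(\eps_0)$.

\medskip\noindent
\emph{Step 2: finite bend constants.}
Let $\Gamma$ be a compact subset of $(\gamma(\eps_0),\frac1{15})$. Choose $\eps_1\in(0,\eps_0)$ with $\gamma(\eps_1)>\max\Gamma$. For $\eps\in[\eps_1,\eps_0]$, the reduced map $\mathcal F$ is smooth in all its variables, including $\delta$, and its zeros on the branch are non-degenerate. Hence there is $\delta_0\in(0,1/\kappa_0)$ such that this compact arc persists for $0<\delta\leq\delta_0$ and still satisfies \eqref{eq:open}. After decreasing $\delta_0$, the intermediate value theorem shows that $\gamma$ takes every value in $\Gamma$ along each perturbed arc.

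Thus, for all $\gamma\in\Gamma$ and $\kappa=1/\delta\geq1/\delta_0$, we have a solution of $F=0$ satisfying \eqref{eq:open}. With $U(\tau,\omega)$ as in \eqref{eq:wave}, put
\[
n(e^t\omega):=\bigl(1-\delta^2|U(\delta t,\omega)|^2\bigr)^{1/2}\omega+\delta U(\delta t,\omega).
\]
This map solves the Euler--Lagrange system in $\R^3\setminus\{0\}$ and is smooth there by Schauder theory. It belongs to $H^1_{\mathrm{loc}}(\R^3)$ because $|\nabla n|\leq C/r$. It satisfies \eqref{eq:spiral} with $\varpi=\delta\beta\neq0$. The profile $U$ is invariant under $R_{2\pi/5}$, and $\Pi U=\eps J\nabla(A+yB\cos5\varphi)$ with $y\neq0$. This proves statements $(2)$ and $(3)$.

\medskip\noindent
\emph{Step 3: minimality.}
The map $n$ is odd. By \eqref{eq:open}, it lies in $\cU_\eta$ with $\eta=C_2\delta\eps$, where $C_2$ depends only on $C_1$. Choosing $C_2\eps_0\leq\eta_0$, we have $\kappa\eta\leq\eta_0$, so Proposition~\ref{prop:min} applies. A competitor in a bounded Lipschitz domain, extended by $n$, is admissible in \eqref{eq:stability}. This proves $(1)$.

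Finally, \eqref{eq:spiral} shows that the dilates of $n$ are its rotated copies, and that each copy occurs along a sequence of radii tending to zero. By $(2)$ and $(3)$, no copy is invariant under all dilations.
\end{proof}

\subsection{Decrease of the normalized energy}

We use the small-energy theorem of Hardt, Kinderlehrer, and Lin~\cite[Section~2]{HKL86} in the following form. There is $\eps_*>0$, depending on the Frank constants, such that a minimizer with $\rho^{-1}\int_{B_\rho}|\nabla n|^2\leq\eps_*$ is smooth in $B_{\rho/2}$. Each of its derivatives there is bounded in terms of $\rho$ and the constants.

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Normalize $k_1=1$ and $k_2=\gamma<1$. Take $k_3$ so large that Proposition~\ref{prop:min} applies to $u=h$ and
\begin{equation}\label{eq:large}
k_3>8(1-\gamma),\qquad\tfrac12k_3>2-k_2-k_4.
\end{equation}
Let $\nu\in(-\frac12,0)$ solve $k_3\nu(\nu+1)=2\gamma-2$. Let $V_0(\omega)=e_3\times\omega$, so that $L_\gamma V_0=(2\gamma-2)V_0$.

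\medskip\noindent
\emph{Step 1: twisted boundary data.}
Choose $\phi\in C_c^\infty((\frac12,2))$ with $\phi(1)=1$, and put
\[
m_\eps:=\frac{h+\eps\phi(r)V_0}{|h+\eps\phi(r)V_0|}.
\]
Let $v_\eps$ be a minimizer in $B_1$ with the trace of $m_\eps$, extended by $m_\eps$ outside $B_1$. Since $h$ is a critical point,
\[
E(v_\eps;B_2)\leq E(m_\eps;B_2)\leq E(h;B_2)+C\eps^2.
\]
By \eqref{eq:stability}, there is $a_\eps$ with $\|\nabla(v_\eps-h_{a_\eps})\|\leq C\eps$. As $v_\eps=h$ outside $B_2$, this forces $|a_\eps|\leq C\eps$. Put $n_\eps=v_\eps(\cdot+a_\eps)$. Along a sequence $\eps\to0$,
\[
a_\eps/\eps\to\alpha\in\R^3,\qquad(n_\eps-h)/\eps\rightharpoonup w\quad\text{in }\dot H^1.
\]
The limit satisfies $w\cdot h=0$. Outside $B_1$ it equals $\phi V_0+(\alpha\cdot\nabla)h$, so its trace on $\partial B_1$ is $V_0+\nabla(\alpha\cdot\omega)$.

\medskip\noindent
\emph{Step 2: identification of the limit.}
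By the small-energy theorem, $n_\eps\to h$ smoothly on compact subsets of $B_1\setminus\{0\}$. The tangential part of $(n_\eps-h)/\eps$ then solves a linear elliptic system with uniformly smooth coefficients. Hence it also converges smoothly on these sets, and $w$ solves \eqref{eq:jacobi} for $t<0$.

By \eqref{eq:spectrum} and \eqref{eq:large}, all eigenvalues of $L_\gamma$ exceed $-k_3/4$. Each Fourier coefficient of $w$ is therefore a combination of two real powers of $r$, one with exponent above $-\frac12$ and one with exponent below. Since $w/r\in L^2$, only the former occurs. The boundary values now give
\begin{equation}\label{eq:w}
w=r^\nu V_0+\nabla(\alpha\cdot\omega)\qquad\text{in }B_1.
\end{equation}

\medskip\noindent
\emph{Step 3: the derivative of the normalized energy.}
For $r\in[\frac14,\frac12]$, radial inner variations of the minimizer $n_\eps$ give
\[
E(n_\eps;B_r)=r\int_{\partial B_r}\bigl(W(n_\eps)-W_{\nabla n}(n_\eps)\omega\cdot\partial_rn_\eps\bigr).
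\]
Using \eqref{eq:WP} and \eqref{eq:polar}, we deduce that
\[
r\frac{\mathrm d}{\mathrm dr}\frac{E(n_\eps;B_r)}r=\int_{\partial B_r}W_{\nabla n}(n_\eps)\omega\cdot\partial_rn_\eps
=\eps^2\int_{\Sph^2}\bigl[k_3(w+w_t)-2w\bigr]\cdot w_t+o(\eps^2).
\]
For the saddle-splay term, write $n_\eps=f\omega+V$ on $\partial B_r$. By \eqref{eq:S} and \eqref{eq:polar},
\[
\frac1r\int_{B_r}S(n_\eps)=\int_{\Sph^2}\bigl(2-|V|^2+2(f-1)\dv V\bigr)=8\pi-\eps^2\int_{\Sph^2}|w|^2+o(\eps^2),
\]
where the error is $o(\eps^2)$ in $C^1([\frac14,\frac12])$. The two terms in \eqref{eq:w} are orthogonal on $\Sph^2$. Therefore
\[
r\frac{\mathrm d}{\mathrm dr}\Theta_{v_\eps}(a_\eps,r)=\eps^2\nu r^{2\nu}\bigl[k_3(1+\nu)-2+k_2+k_4\bigr]\int_{\Sph^2}|V_0|^2+o(\eps^2),
\]
uniformly on $[\frac14,\frac12]$. The bracket is positive by \eqref{eq:large}, and $\nu<0$. So the derivative is negative on this interval for all sufficiently small $\eps$ in the sequence.
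\end{proof}

\end{document}
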